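\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Higher redshift for tensors with compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The tensor of a commutative ring spectrum $R$ with a torus is an iterate of topological Hochschild homology (THH). Rognes predicted that, for a compact Lie group $G$ of rank $k$, the chromatic height of $(R\otimes G)^{hG}$ exceeds that of $R$ by $k$. We determine the groups for which this holds. For tori we prove it for connective $R$, at every prime, height and rank. For each group with nonabelian identity component we give a counterexample. The counterexamples come from identifying the geometric fixed points of $R\otimes G$ with a nonequivariant tensor.
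\end{abstract}

\maketitle

\section{Introduction}

The height of a commutative ring spectrum records which Morava K-theories detect it. Computations of Ausoni and Rognes \cite{AR} suggested that algebraic K-theory raises height by one, a phenomenon called redshift. For commutative ring spectra this is now a theorem, with the upper bound proved in \cite{LMMT,CMNN} and the lower bound in \cite{BSY}.

In computations, redshift appears when one takes homotopy fixed points for the circle action on topological Hochschild homology (THH). For commutative $R$ we have $\THH(R)\simeq R\otimes S^1$ \cite{MSV}, so the circle can be replaced by any compact Lie group $G$. Rognes predicted that if $G$ has rank $k$, then $(R\otimes G)^{hG}$, or the corresponding Tate construction, has height $k$ more than $R$ \cite{Rognes}. His evidence came from $H\FF_p$, with $G$ a small torus or a group of rank one. For the torus $\TT^k$, higher redshift is also a motivation for the higher topological cyclic homology of Brun, Carlsson, Douglas and Dundas \cite{BCD,CDD}.

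The closest earlier result is due to Veen \cite{Veen}. For $p\geq5$ and $k\leq p$, he shows that $v_{k-1}$ is nonzero in the $(k-1)$st connective Morava K-theory of $(H\FF_p\otimes\TT^k)^{h\TT^k}$. See also \cite{Fang} on detection questions of this kind. To find the height, one needs all powers of this class. Redshift for K-theory does not provide them, because the iterated trace
\[
K(K(\cdots K(R)\cdots))\longrightarrow (R\otimes\TT^k)^{h\TT^k}
\]
bounds the height of its target only from above. When $k=1$ one can get around this with the Dundas--Goodwillie--McCarthy theorem. Our first result treats all $k$. Heights are measured after $p$-completion, so $H\FF_p$, $H\ZZ$ and $ku$ have heights $-1$, $0$ and $1$.

\begin{theorem}\label{thm:A}
Let $p$ be any prime. Let $R$ be a connective commutative ring spectrum with $R/p\neq0$ and finite height $n\geq-1$. For every $k\geq1$, the spectrum $(R\otimes\TT^k)^{h\TT^k}$ has height exactly $n+k$.
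\end{theorem}

In particular, every power of $v_{k-1}$ is nonzero in Veen's setting, with no restriction on $k$ or $p$. The situation for nonabelian groups is different.

\begin{theorem}\label{thm:B}
Let $G$ be a compact Lie group of rank $k$ with nonabelian identity component. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $n=0$ and $R=H\OO$, where $\OO$ is the ring of integers in a complete algebraically closed extension of $\QQ_p$.
\item[(b)] $p$ is odd, $R$ is a connective, complex orientable, commutative ring spectrum of finite height $n\geq1$, and $\THH(R)\to R$ is a $K(n)$-equivalence.
\end{enumerate}
Then $(R\otimes G)^{hG}$ has height at most $n+k-1$.
\end{theorem}

Case (b) includes $ku$ and the connective cover of Morava E-theory $E_n$, by \cite{RognesGalois}. For example, $(ku\otimes SU(2))^{hSU(2)}$ has height one at odd primes, where the prediction is two. Together, the theorems give a classification.

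\begin{corollary}\label{cor:C}
Let $p$ be any prime and $G$ a compact Lie group of rank $k$. The functor $R\mapsto(R\otimes G)^{hG}$ raises height by $k$ on all $R$ as in Theorem~\ref{thm:A} if and only if the identity component of $G$ is a torus.
\end{corollary}

Our approach follows Van Niel's study of twisted THH \cite{VanNiel}. That paper obtains algebraic structure on a tensor from maps of free $C_p$-spaces, and it reduces equivariant questions to classical THH by taking geometric fixed points. We apply this reduction to the free $C_p$-space $G$. The geometric fixed points of $R\otimes G$ are $R\otimes(G/C_p)$, and for nonabelian $G$ a loop in $G/C_p$ has finite order. The resulting relation obstructs redshift.

For tori, the same reduction computes the leading terms of the classes $v_i$, which Veen calls Rognes classes. We then map $R\otimes\TT^k$ to a ring with even homotopy groups, where no differential can hit their powers. Detecting redshift in an even relative THH is an idea of Hahn and Wilson \cite{HW}. Building even base rings from Wilson spaces is an idea of Hahn, Raksit and Wilson \cite{HRW}. We show that this can be repeated equivariantly, one circle at a time, while the B\"okstedt classes of the circles remain independent.

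\subsection{Organization}
Section~\ref{sec:tensors} recalls tensors and heights, and proves a general upper bound. Section~\ref{sec:even} constructs the even rings, which Section~\ref{sec:tori} uses to prove Theorem~\ref{thm:A}. Section~\ref{sec:failure} proves Theorem~\ref{thm:B} and Corollary~\ref{cor:C}.

\subsection{Notation and conventions}
Spectra are $p$-local unless stated otherwise, and commutative means $E_\infty$. A \emph{$G$-ring} is a commutative ring spectrum with a Borel $G$-action. A spectrum is \emph{even} if its odd homotopy groups vanish. Elements of homotopy rings are homogeneous. For a module spectrum $N$, we write $N/(x_1,\dots,x_r)$ for the iterated cofiber. We use the Hazewinkel generators $v_i$, with $v_0=p$. Hochschild homology $\HH$ is derived, and $\LL$ is the algebraic cotangent complex.

\section{Tensors and heights}\label{sec:tensors}

\subsection{Tensors and geometric fixed points}
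The functor $X\mapsto R\otimes X$ from spaces to commutative ring spectra preserves colimits and sends a point to $R$. The basepoint, collapse and pinch maps of the circle induce the unit, augmentation and coproduct of $\THH(R)$. Also, $R\otimes G$ is the free $G$-ring on $R$: a map from $R$ to the underlying ring of a $G$-ring $E$ extends uniquely to an equivariant map $R\otimes G\to E$.

If $X$ is a free $C_p$-space, then $R\otimes X$ underlies the twisted tensor $(N_e^{C_p}R)\otimes_{C_p}X$, whose geometric fixed points are $R\otimes(X/C_p)$ \cite{BCD}. For the circle, this is the formula $\Phi^{C_p}\THH_{C_p}(A)\simeq\THH(\Phi^{C_p}A)$ of \cite{VanNiel} with $A=N_e^{C_p}R$. We use it through the map to the Tate construction,
\[
\varphi\colon R\otimes(X/C_p)\longrightarrow(R\otimes X)^{tC_p}.
\]
Explicitly, each orbit $Q\subset X$ has a Tate diagonal $R\to(R\otimes Q)^{tC_p}$, and these assemble over $X/C_p$ to give $\varphi$. It is a map of commutative ring spectra, natural in $R$ and $X$. For $X=S^1$ it is the cyclotomic Frobenius \cite[Section IV.2]{NS}.

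Let $t$ be the Euler class of the standard character of $C_p$, and let $x\in H^2(\CC P^\infty;\FF_p)$ be the standard coordinate.

\begin{lemma}\label{lem:frob}
Let $A$ be a discrete $\FF_p$-algebra and $X$ a finite free $C_p$-complex. The map $\varphi$ and the collapse $X\to *$ give a ring map
\[
HA\longrightarrow F\big((X/C_p)_+,HA^{tC_p}\big).
\]
It sends $x$ to $x-(t+s)^{1-p}x^p$, where $s$ is, up to sign, the pullback of $t$ along $X/C_p\to BC_p$.
\end{lemma}

\begin{proof}
The permutation representations $\CC[Q]$ form a bundle $\rho$ over $X/C_p\times BC_p$, with Chern roots $i(t+s)$ for $i\in\FF_p$. Let $\bar\rho$ be its reduced part and $L$ the line bundle with Euler class $x$. Apply naturality of the Tate diagonal to $x\colon\Sigma^{-2}\CC P^\infty\to HA$. The image of $x$ is the total power $e(L\otimes\rho)$, divided by $e(\bar\rho)$ to account for the desuspension. This quotient is
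\[
\prod_{i\in\FF_p}\big(x+i(t+s)\big)\Big/\prod_{i\neq0}i(t+s)=x-(t+s)^{1-p}x^p.\qedhere
\]
\end{proof}

\subsection{Heights of homotopy fixed points}

\begin{definition}
The \emph{height} $\hgt(R)$ of a commutative ring spectrum is the least $n\geq-1$ such that $K(m)\wedge R^\wedge_p=0$ for all $m>n$. Here $K(0)=H\QQ$.
\end{definition}

A ring map $R\to R'$ gives $\hgt(R)\geq\hgt(R')$. Tensors and homotopy fixed points preserve $p$-adic equivalences, so we may $p$-complete their inputs. We need the following results. Recall that a ring spectrum is $K(m)$-acyclic exactly when it is $T(m)$-acyclic.

\begin{theorem}\label{thm:known}
Let $R$ be a $p$-complete commutative ring spectrum.
\begin{enumerate}
\item \cite{Hahn} If $R$ is $K(m)$-acyclic, then it is $K(m+1)$-acyclic.
\item \cite{LMMT,CMNN} We have $\hgt(K(R))\leq\hgt(R)+1$.
\item \cite{BSY} If $n\geq1$ and $K(n)\wedge R\neq0$, then $R$ has a commutative ring map to the Lubin--Tate spectrum $E_n(\kappa)$ for some algebraically closed field $\kappa$ of characteristic $p$.
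\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:upper}
Let $G$ be a compact Lie group with maximal torus $T$, and let $E$ be a $G$-ring. Then
\[
\hgt(E^{hG})=\hgt(E^{hT})\leq\hgt(E)+\dim T.
\]
\end{proposition}

\begin{proof}
Assume that $E$ is $p$-complete. For a circle, the multiplicative trace \cite{BGT} and the freeness of $\THH(E)$ give ring maps
\[
K(E)\to\THH(E)^{hS^1}\to E^{hS^1}.
\]
The inequality follows from Theorem~\ref{thm:known}(2) by induction on $\dim T$.

Next let $F$ be a finite group and $D$ a $K(m)$-acyclic $F$-ring. Freeness gives a ring map $(N_e^FD)^F\to D^{hF}$ from the genuine fixed points of the norm. Isotropy separation gives the source a finite filtration. Its quotients are homotopy orbits of the spectra $\Phi^HN_e^FD\simeq D^{\wedge F/H}$, which are $K(m)$-acyclic. Hence $D^{hF}$ is $K(m)$-acyclic. Taking $D=E^{hT}$ shows that $\hgt(E^{hN})=\hgt(E^{hT})$, where $N$ is the normalizer of $T$.

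Finally, $\chi(G/N)=1$, so the Becker--Gottlieb transfer splits the ring map $E^{hG}\to E^{hN}$ as a map of spectra. These two rings therefore have the same height.
\end{proof}

For lower bounds we will use two standard observations.

\begin{lemma}\label{lem:test}
Let $B$ be an even commutative ring spectrum with a $p$-typical coordinate.
\begin{enumerate}
\item Let $N$ be a compact $B$-module and $y\in\pi_*B$. If $N/y$ is even and nonzero, then $N[y^{-1}]\neq0$.
\item Suppose that $v_0,\dots,v_{m-1}$ act nilpotently and $v_m$ acts invertibly on some nonzero $B$-module $N$. Then $K(m)\wedge B\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise some $y^a$ is null on $N$, by compactness. Then $N/y^a$ is the sum of $N$ and an odd suspension of $N$. It is also even, being built from even suspensions of $N/y$. So $N=0$, a contradiction.

(2) The cofiber of a nilpotent self-map of a nonzero module is nonzero. Hence $N/(v_0,\dots,v_{m-1})[v_m^{-1}]\neq0$, and so $B/(v_0,\dots,v_{m-1})[v_m^{-1}]\neq0$. This module is a retract of its smash product with $BP$. The ideal $I_m=(v_0,\dots,v_{m-1})$ is invariant, as is $v_m$ modulo $I_m$, so $v_m^{-1}BP/I_m\wedge B\neq0$. The first factor is Bousfield equivalent to $K(m)$ \cite{Ravenel}.
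\end{proof}

\section{Even rings with a torus action}\label{sec:even}

Call a map of discrete commutative rings $A\to A'$ \emph{quasi-lci} if $\LL_{A'/A}$ has Tor-amplitude in homological degrees $[0,1]$. Such maps are closed under composition.

\subsection{Reduction to three cases}

\begin{lemma}\label{lem:reduce}
Let $R$ be as in Theorem~\ref{thm:A}. There is a commutative ring map $R\to e$, where $e$ has the following form and $\kappa$ is algebraically closed of characteristic $p$.
\begin{enumerate}
\item If $n=-1$, then $e=H\kappa$.
\item If $n=0$, then $e=H\OO$, with $\OO$ as in Theorem~\ref{thm:B} and with residue field $\kappa$.
\item If $n\geq1$, then $e=\tau_{\geq0}E_n(\kappa)$, so that $\pi_*e=W(\kappa)[[u_1,\dots,u_{n-1}]][u]$ with $|u|=2$.
\end{enumerate}
In each case $\ZZ\to\pi_*e$ is quasi-lci, and there is a commutative ring map $e\to H\kappa$.
\end{lemma}

\begin{proof}
Assume that $R$ is $p$-complete. For (1), map $\pi_0R/p\neq0$ to a field. For (3), use Theorem~\ref{thm:known}(3) and the connectivity of $R$. In case (2), $p$ lies in the Jacobson radical of $\pi_0R$ and is not nilpotent. So $\pi_0R$ maps to a domain in which $p$ is a nonzero nonunit, and hence to a rank one valuation ring of mixed characteristic. Now pass to the completed algebraic closure.

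In case (1) we have $\LL_{\kappa/\FF_p}=0$. In case (2), $\LL_{\OO/\ZZ}[1/p]$ is a vector space in degree zero and $\LL_{\OO/\ZZ}/p\simeq\OO/p[1]$ \cite[Section 4]{BMS}. In case (3), $\ZZ_{(p)}\to\pi_*e$ is a regular map, so its cotangent complex is flat. Each of these gives the required amplitude. The map to $H\kappa$ is truncation followed by passage to the residue field.
\end{proof}

We fix a $p$-typical coordinate on $e$ with $v_i=0$ for $i>n$. In case (3) we take the usual one, for which
\begin{equation}\label{eq:LT}
v_i=u_iu^{p^i-1}\quad(0<i<n),\qquad v_n=u^{p^n-1}.
\end{equation}

\subsection{Relative THH}
The next two lemmas are variants of constructions in \cite{HRW}. Below, a \emph{polynomial algebra} may have infinitely many generators. They lie in even degrees, and some generators of degree zero may be inverted.

\begin{lemma}\label{lem:wilson}
Let $B$ be an even commutative $MU$-algebra. There is a map $P\to B$ of commutative $MU$-algebras such that $P$ is connective, $\pi_*P$ is polynomial over $\ZZ_{(p)}$, $H_*(P;\FF_p)$ is polynomial over $\FF_p$, and the image of $\pi_*P$ contains $\pi_{>0}B$ and $(\pi_0B)^\times$.
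\end{lemma}

\begin{proof}
The spectrum $gl_1B$ is even, and the unlocalized spectrum $MU$ has even cells. So each element of $\pi_{2i}gl_1B$ extends to a map $\Sigma^{2i}MU\to gl_1B$. Its adjoint is a commutative ring map $\Sigma^\infty_+\Omega^\infty\Sigma^{2i}MU\to B$. Let $P$ be the smash product of $MU$ with the sources of all these maps. By Wilson \cite{Wilson}, the identity component of $\Omega^\infty\Sigma^{2i}MU$ has polynomial $\ZZ_{(p)}$-homology on even generators. Its group of components is $\ZZ$ if $i=0$ and trivial otherwise. The Atiyah--Hirzebruch spectral sequence for $\pi_*P$ collapses, and the claims follow.
\end{proof}

\begin{lemma}\label{lem:relative}
Let $P\to Y$ be a map of connective even commutative ring spectra such that $\pi_*P\to\pi_*Y$ is surjective and quasi-lci. Then $Y'=\THH(Y/P)$ is connective and even, $\pi_0Y'=\pi_0Y$, and $\pi_*Y\to\pi_*Y'$ is flat and quasi-lci.
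\end{lemma}

\begin{proof}
Write $A=\pi_*Y$ and $A'=\pi_*Y'$. The hypotheses give $\LL_{A/\pi_*P}\simeq F[1]$ for a flat $A$-module $F$. The Hochschild--Kostant--Rosenberg filtration then identifies $\HH_*(A/\pi_*P)$ with the divided power algebra $\Gamma_A(F)$, with $F$ in Hochschild degree two. Filtering $P$ and $Y$ by their Whitehead towers gives a multiplicative B\"okstedt spectral sequence
\[
\HH_*(A/\pi_*P)\Longrightarrow A'.
\]
It is concentrated in even degrees, so it collapses. Thus $A'$ has an exhaustive multiplicative filtration $A=A'_0\subset A'_1\subset\cdots$ with associated graded $\Gamma_A(F)$. This proves every claim except the quasi-lci property.

The divided power algebra on one generator over $\ZZ_{(p)}$ is
\[
\ZZ_{(p)}[y_0,y_1,\dots]/(y_i^p-py_{i+1}),
\]
which is a filtered colimit of flat complete intersections. Since $F$ is a filtered colimit of finite free modules, $A\to\Gamma_A(F)$ is quasi-lci.

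To pass to $A'$, form the Rees algebra $\mathcal A=\bigoplus_iA'_ih^i$. Give a cyclic $A'$-module $N$ the quotient filtration, and let $\mathcal N$ be its Rees module. Put $C=\LL_{\mathcal A/A[h]}\otimes^L_{\mathcal A}\mathcal N$. Then
\[
C/h\simeq\LL_{\Gamma_A(F)/A}\otimes^L_{\Gamma_A(F)}\operatorname{gr}N
\]
has no homology above degree one. So $h$ is surjective on $H_j(C)$ for $j\geq2$. These modules have nonnegative Rees grading, and therefore vanish. Inverting $h$ shows that $\LL_{A'/A}\otimes^L_{A'}N$ has no homology above degree one, as required.
\end{proof}

\subsection{The construction}
Recall B\"okstedt's computation $\pi_*\THH(H\FF_p)=\FF_p[\mu]$, with $|\mu|=2$. Suppose that the underlying ring of a $\TT^k$-ring $E$ is an $H\FF_p$-algebra. The action of the $j$th coordinate circle $S^1_j$ gives a map $\THH(H\FF_p)\to E$. We write $\mu_j$ for the image of $\mu$.

\begin{proposition}\label{prop:cover}
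For each $k\geq0$ there is a map $Y_k\to\bar Y_k$ of connective even commutative $MU$-algebras with $\TT^k$-action, which nonequivariantly receives a map from $e\to H\kappa$, such that:
\begin{enumerate}
\item $\pi_*e\to\pi_*Y_k$ and $\kappa\to\pi_*\bar Y_k$ are flat, quasi-lci, and isomorphisms in degree zero;
\item $\mu_1,\dots,\mu_k\in\pi_*\bar Y_k$ are algebraically independent over $\FF_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with $Y_0=e\wedge MU$ and $\bar Y_0=H\kappa\wedge MU$. Suppose that $Y_{k-1}\to\bar Y_{k-1}$ has been constructed. The homotopy fixed point spectral sequences for $\TT^{k-1}$ collapse. So both fixed point rings are even, and their homotopy groups surject onto $\pi_*Y_{k-1}$ and $\pi_*\bar Y_{k-1}$. Any lift of a unit is a unit, since multiplication by it is an equivariant equivalence.

Apply Lemma~\ref{lem:wilson} to get maps
\[
P\to Y_{k-1}^{h\TT^{k-1}}\qquad\text{and}\qquad P'\to\bar Y_{k-1}^{h\TT^{k-1}},
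\]
and put $\bar P=P\wedge_{MU}P'$. A local ring is generated by its units, so $\pi_*P\to\pi_*Y_{k-1}$ and $\pi_*\bar P\to\pi_*\bar Y_{k-1}$ are surjective. Their sources are polynomial and their targets are quasi-lci over $\ZZ$. By the transitivity triangle, both maps are quasi-lci. Define
\[
Y_k=\THH(Y_{k-1}/P),\qquad\bar Y_k=\THH(\bar Y_{k-1}/\bar P).
\]
The torus $\TT^{k-1}$ acts on the inputs through $P$-algebra and $\bar P$-algebra maps. Together with the new circle, this gives compatible $\TT^k$-actions through $MU$-algebra maps. Lemma~\ref{lem:relative} proves evenness and (1).

For (2), observe that
\[
\bar Y_k/\mu_k\simeq\bar Y_k\wedge_{\THH(H\FF_p)}H\FF_p\simeq\THH\big(\bar Y_{k-1}/(\bar P\wedge H\FF_p)\big).
\]
The ring $H_*(\bar P;\FF_p)$ is polynomial and surjects onto $\pi_*\bar Y_{k-1}$, which is quasi-lci over $\FF_p$. So Lemma~\ref{lem:relative} shows that $\bar Y_k/\mu_k$ is even. Therefore $\mu_k$ is a nonzerodivisor in $\pi_*\bar Y_k$.

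The augmentation $\bar Y_k\to\bar Y_{k-1}$ kills $\mu_k$. Hence a polynomial relation for $\mu_k$ over $\pi_*\bar Y_{k-1}$ has zero constant term, and we may divide it by $\mu_k$ and repeat. Thus $(\pi_*\bar Y_{k-1})[\mu_k]\to\pi_*\bar Y_k$ is injective, and (2) follows by induction.
\end{proof}

\section{Computation of the height for tori}\label{sec:tori}

\subsection{The Rognes classes}
Let $Y$ be an even commutative $MU$-algebra with $\TT^k$-action, and put $B=Y^{h\TT^k}$. The coordinate characters have Euler classes $t_1,\dots,t_k\in\pi_{-2}B$. The cofiber of any subset of them is the fixed point spectrum of a subtorus, and so is even. Thus they form a regular sequence in $\pi_*B$ with quotient $\pi_*Y$. Every $p$-typical coordinate on $Y$ lifts to one on $B$: choose any lift and apply Cartier's $p$-typification.

The following is a formal group version of the formula for the Rognes classes in \cite{Veen}.

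\begin{lemma}\label{lem:rognes}
Let $E$ be an even commutative $MU$-algebra with $S^1$-action, with a nonequivariant commutative ring map $H\FF_p\to E$. Choose a $p$-typical coordinate on $E^{hS^1}$ which lifts the coordinate coming from $H\FF_p$. Then
\[
v_i\equiv t\mu^{p^i}\pmod{t^2}\qquad\text{for all }i\geq0.
\]
\end{lemma}

\begin{proof}
We use three facts from \cite[Section IV.4]{NS}. There is a map of cyclotomic commutative rings $H\ZZ_p^{\mathrm{triv}}\to\THH(H\FF_p)$. With $\mu$ suitably normalized,
\[
\pi_*\THH(H\FF_p)^{hS^1}=\ZZ_p[\mu,t]/(t\mu-p).
\]
Finally, the composite $\bar\varphi$ of $\varphi$ with $\THH(H\FF_p)^{tC_p}\to H\FF_p^{tC_p}$ sends $\mu$ to an $\FF_p^\times$-multiple of $t^{-1}$. In particular $\bar\varphi$ is injective on homotopy groups.

The map from $H\ZZ_p$ gives an additive coordinate $y$ on $\THH(H\FF_p)^{hS^1}$. The unit from $H\FF_p$ gives a coordinate $z$ on $\THH(H\FF_p)$. We have $\bar\varphi(y)=x$, while $\bar\varphi(z)=x-t^{1-p}x^p$ by Lemma~\ref{lem:frob} for $X=C_p$. Hence $z=y-\mu^{p-1}y^p$ over $\FF_p[\mu]$, or equivalently
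\[
y=\sum_{i\geq0}\mu^{p^i-1}z^{p^i}.
\]
Use this equation to define a lift of $z$ to $\THH(H\FF_p)^{hS^1}$. The lift is $p$-typical, with logarithm coefficients $\ell_i=\mu^{p^i-1}$. The recursion $p\ell_i=\sum_{0\leq j<i}\ell_jv_{i-j}^{p^j}$ gives $v_i\equiv p\ell_i=t\mu^{p^i}$ modulo $p^2$, and hence modulo $t^2$. Mapping to $E^{hS^1}$ proves the lemma for one choice of coordinate.

Any other choice is congruent to this one modulo $t$. The isomorphism between them is classified by a map $BP_*BP\to\pi_*E^{hS^1}$ which sends both $I_i$ and the kernel of the counit into $(t)$. The difference $\eta_R(v_i)-\eta_L(v_i)$ lies in the product of these two ideals, so it maps into $(t^2)$.
\end{proof}

\subsection{The computation}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $m=n+k$. Since $R\otimes\TT^k$ is an $R$-algebra, Proposition~\ref{prop:upper} gives the upper bound $m$. For the lower bound, it suffices by freeness to find a $\TT^k$-ring under $e$ whose homotopy fixed points are not $K(m)$-acyclic after $p$-completion.

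Let $Y\to\bar Y$ be the map of Proposition~\ref{prop:cover}, and let $B=Y^{h\TT^k}$. Lift the coordinate of $e$ to a $p$-typical coordinate on $B$. If $n\geq1$, also lift $u$ and the $u_i$ to $\pi_*B$, keeping their names. For $i>n$ we can write
\[
v_i=\sum_{j=1}^ka_{ij}t_j,\qquad a_{ij}\in\pi_*B.
\]
When $n\geq2$ we use \eqref{eq:LT} to write, in addition,
\[
v_n=u^{p^n-1}+\sum_ja_{nj}t_j,\qquad v_i=u_iu^{p^i-1}+\sum_ja_{ij}t_j\quad(0<i<n).
\]
Map these equations to $\bar Y^{hS^1_j}$. There $t_l$ vanishes for $l\neq j$, and $u$ lies in $(t_j)$. By Lemma~\ref{lem:rognes}, the image of $a_{ij}$ in $\pi_*\bar Y$ is $\mu_j^{p^i}$ whenever $i>n$ or $i=n\geq2$.

Let $d_c$ be the determinant of $(a_{ij})$ on the rows $c\leq i<c+k$. For $c=n+1$, and for $c=n\geq2$, its image in $\pi_*\bar Y$ is $\Delta^{p^c}$, where
\[
\Delta=\det\big(\mu_j^{p^i}\big)_{0\leq i<k,\ 1\leq j\leq k}.
\]
This is a nonzero polynomial in the $\mu_j$, so it is not nilpotent by Proposition~\ref{prop:cover}(2). Set $d=d_{n+1}$ if $n\leq1$, and $d=d_nd_{n+1}$ otherwise.

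We now replace $Y$ by the even $\TT^k$-ring $Y[d^{-1}]$, and $B$ by its homotopy fixed points. Then $d$ is a unit in $\pi_*B$. The ring $\pi_*Y$ is still flat over $\pi_*e$, and it maps to the nonzero $\kappa$-algebra $\pi_*\bar Y[\Delta^{-1}]$. We obtain the following property.
\begin{itemize}
\item[$(*)$] The sequence $t_1,\dots,t_k$, followed by lifts of any regular sequence in $\ker(\pi_*e\to\kappa)$, is regular in $\pi_*B$ and has nonzero quotient.
\end{itemize}
The iterated cofiber of $B$ by such a sequence is even and nonzero. This remains true after changing the sequence by an invertible matrix, since the algebraic Koszul complex changes only by an isomorphism.

\emph{Case $n\leq1$.} The sequence $v_0,\dots,v_n$ in $\pi_*e$ is empty, or $p$, or $p,u^{p-1}$. It is regular in each case. The sequence $v_{n+1},\dots,v_m$ differs from $t_1,\dots,t_k$ by an invertible matrix. By $(*)$, the module $B/(v_0,\dots,v_m)$ is even and nonzero. Lemma~\ref{lem:test}(1) gives $B/(v_0,\dots,v_{m-1})[v_m^{-1}]\neq0$, and Lemma~\ref{lem:test}(2) gives $K(m)\wedge B\neq0$. Completion matters only if $m=0$. In that case $Y$ is an $H\FF_p$-module, so $B$ is already $p$-complete.

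\emph{Case $n\geq2$.} Here $v_0,\dots,v_n$ is not regular in $\pi_*e$, and we use another sequence. Since $d_n$ is a unit, there are unique $s_1,\dots,s_k\in\pi_*B$ such that the elements $r_i=\sum_ja_{ij}s_j$ satisfy
\[
r_n=-1,\qquad r_{n+1}=\dots=r_{m-1}=0.
\]
By Cramer's rule, $r_m=\pm d_{n+1}/d_n$ is a unit. Define
\[
t'_j=t_j-u^{p^n-1}s_j,\qquad w_i=u_i+u^{p^n-p^i}r_i\quad(0<i<n).
\]
Modulo $(t'_1,\dots,t'_k)$ we then have
\begin{equation}\label{eq:congruence}
v_i\equiv
\begin{cases}
u^{p^i-1}w_i & 0<i<n,\\
0 & n\leq i<m,\\
u^{p^n-1}r_m & i=m.
\end{cases}
\end{equation}
Consider the compact module
\[
N=B/(t'_1,\dots,t'_k,p,w_1,\dots,w_{n-1}).
\]
With $u$ appended, its defining sequence differs from $t_1,\dots,t_k,p,u_1,\dots,u_{n-1},u$ by a unipotent matrix. So $N/u$ is even and nonzero by $(*)$, and $N[u^{-1}]\neq0$ by Lemma~\ref{lem:test}(1).

Each member of the defining sequence acts nilpotently on $N$. By \eqref{eq:congruence}, the elements $v_0,\dots,v_{m-1}$ act nilpotently on $N[u^{-1}]$, and $v_m$ acts invertibly. Lemma~\ref{lem:test}(2) gives $K(m)\wedge B\neq0$.
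\end{proof}

\begin{remark}
Connectivity is needed. If $R$ is $E_n$-local, then so are $R\otimes\TT^k$ and its homotopy fixed points.
\end{remark}

\begin{corollary}\label{cor:bounds}
Let $R$ be as in Theorem~\ref{thm:A}. Let $G$ be a compact Lie group of rank $k$ with identity component $G_0$, and let $b$ be the dimension of the abelianization $G_0^{\mathrm{ab}}$. Then
\[
n+b\leq\hgt\big((R\otimes G)^{hG}\big)\leq n+k.
\]
\end{corollary}

\begin{proof}
The upper bound is Proposition~\ref{prop:upper}. A maximal torus surjects onto $G_0^{\mathrm{ab}}$ with connected kernel, so some subtorus $T'$ maps isomorphically onto $G_0^{\mathrm{ab}}$. A choice of coset representatives gives a $T'$-map $G\to G_0\to G_0^{\mathrm{ab}}\cong T'$. It induces a ring map $(R\otimes G)^{hG}\to(R\otimes T')^{hT'}$, and the target has height $n+b$.
\end{proof}

\section{Failure of redshift for nonabelian groups}\label{sec:failure}

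In this section we show that $C_p$-Tate constructions of $R\otimes G$ can have smaller height than $R$. We first record a form of Nakayama's lemma.

\begin{lemma}\label{lem:nakayama}
Let $E$ be a connective $C_p$-ring and put $A=\pi_0E/p$. A compact $E^{tC_p}$-module $N$ is zero if its base change to $HA^{tC_p}$ is zero.
\end{lemma}

\begin{proof}
The spectrum $E^{tC_p}$ is $p$-complete and is the limit of the spectra $(\tau_{\leq j}E)^{tC_p}$ \cite[Lemmas I.2.6 and I.2.9]{NS}. The cofiber of $p$ on $H\pi_jE$ has at most two nonzero homotopy groups, and they are $A$-modules. Hence $N\wedge_{E^{tC_p}}(\tau_{\leq j}E)^{tC_p}/p=0$ for all $j$. Since $N$ is dualizable, it is $p$-complete and we may pass to the limit to get $N/p=0$.
\end{proof}

A connected nonabelian compact Lie group $G$ contains a copy of $SU(2)$ or $SO(3)$. Let $S^1\subset G$ be a maximal torus of that subgroup. Its class in $\pi_1G$ has order at most two. Therefore the loop
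\[
\gamma\colon S^1/C_p\longrightarrow G/C_p
\]
satisfies $\gamma^{2p}=1$ in $\pi_1(G/C_p)$. It maps to a generator of $\pi_1BC_p$.

\begin{proposition}\label{prop:blue}
Let $G$ be connected and nonabelian, with $C_p\subset S^1\subset G$ as above. Let $R$ and $n$ be as in Theorem~\ref{thm:B}. Then $D=(R\otimes G)^{tC_p}$ has height at most $n-1$.
\end{proposition}

\begin{proof}
(a) We complete at $p$ throughout. By \cite[Theorem 6.1 and Proposition 6.2]{BMS}, we have $\pi_*\THH(H\OO)=\OO[\mu]$ with $|\mu|=2$, and $\varphi(\mu)$ is a unit in $\pi_*\THH(H\OO)^{tC_p}$.

For degree reasons, $\mu$ is primitive for the coproduct induced by the pinch map. So the degree $2p$ map of the circle multiplies $\mu$ by $2p$. Since $\gamma^{2p}$ is null and $\pi_2R=0$, we get $2p\,\gamma_*\mu=0$ in $\pi_2(R\otimes(G/C_p))$. By naturality, $\varphi(\gamma_*\mu)$ is a unit in $\pi_*D$. Therefore $2p=0$ in $\pi_0D$, and $D$ has height $-1$.

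(b) Let $M=S^1\cup_pe^2$. The loop $\gamma^2$ extends to a map $M\to G/C_p$. Since $p$ is odd, the composite $M\to BC_p$ is an isomorphism on $\pi_1$. So $t$ pulls back to a generator $s$ of $H^2(M;\FF_p)$. We restrict $\varphi$ to a map $R\otimes M\to D$.

Choose a $p$-typical coordinate on $R$, and let $c\in\pi_{2p-2}(R\wedge R)$ be the image of the first polynomial generator of $BP_*BP$. Up to sign, it is the leading coefficient in the change between the left and right coordinates. There is a map
\[
R\wedge R\wedge M_+\longrightarrow R\otimes M
\]
which places the first copy of $R$ at the basepoint and the second at the given point of $M$. Let
\[
z\in\pi_{2p}\big((R\otimes M)/p\big)
\]
be the image of $c\wedge[M]$, where $[M]\in\pi_2(\Sigma^\infty M/p)$ is the reduced class of the top cell. Using the unital multiplication on the mod $p$ Moore spectrum, $\varphi(z)$ defines a $D$-module map $f\colon\Sigma^{2p}D/p\to D/p$. We show that $f$ is an equivalence and is $K(n)$-locally null.

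Put $A=\pi_0R/p$. Since $G$ is connected, this is also $\pi_0(R\otimes G)/p$. By Lemma~\ref{lem:frob}, the two copies of $R$ induce the coordinates
\[
x-t^{1-p}x^p\qquad\text{and}\qquad x-(t\pm s)^{1-p}x^p
\]
on $F(M_+,HA^{tC_p})$. Since $s^2=0$, the class $c$ maps to $\pm st^{-p}$. Evaluating on $[M]$ shows that the base change of $f$ to $HA^{tC_p}$ is multiplication by a unit multiple of $t^{-p}$. Lemma~\ref{lem:nakayama}, applied to the cofiber of $f$, shows that $f$ is an equivalence.

On the other hand, the cell structure of $M$ gives $R\otimes M\simeq\THH(R)\wedge_{\THH(R)}R$. By hypothesis, the augmentation $R\otimes M\to R$ is therefore a $K(n)$-equivalence. It kills $z$, because $[M]$ is a reduced class. Thus $z$ vanishes $K(n)$-locally, and so does $f$.

We conclude that $D/p$ is $K(n)$-acyclic. Since $n\geq1$, so is $D$, and Theorem~\ref{thm:known}(1) finishes the proof.
\end{proof}

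\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $G_0$ be the identity component and put $E=R\otimes G_0$. Choose $S^1\subset G_0$ as above, and a maximal torus $T$ containing it. Since $E$ is connective, the map
\[
E^{tS^1}\longrightarrow(E^{tC_p})^{h(S^1/C_p)}
\]
is a $p$-completion \cite[Lemma II.4.2]{NS}. Its target has height at most $n$, by Propositions~\ref{prop:blue} and~\ref{prop:upper}. For $m>n$, both outer terms of the norm sequence
\[
\Sigma E_{hS^1}\longrightarrow E^{hS^1}\longrightarrow E^{tS^1}
\]
are therefore $K(m)$-acyclic. So $\hgt(E^{hS^1})\leq n$.

Apply Proposition~\ref{prop:upper} to $G$ and to $T/S^1$, and use the $T$-ring map $E\to R\otimes G$. This gives
\[
\hgt\big((R\otimes G)^{hG}\big)=\hgt\big((R\otimes G)^{hT}\big)\leq\hgt(E^{hT})\leq n+k-1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
If $G_0$ is a torus, then $b=k$ in Corollary~\ref{cor:bounds}. Otherwise Theorem~\ref{thm:B}(a) gives a counterexample.
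\end{proof}

\begin{remark}
Replacing homotopy fixed points by the Tate construction does not repair the prediction, since $(R\otimes G)^{tG}$ is an algebra over $(R\otimes G)^{hG}$. By the norm sequence, the two spectra have the same $K(m)$-homology for $m>\max(n,0)$.
\end{remark}

\begin{remark}
For the rings in Theorem~\ref{thm:B} and groups of semisimple rank one, such as $SU(2)$, $SO(3)$ and $U(2)$, our upper and lower bounds agree. The height is then exactly $n+k-1$. We do not determine the exact height for every pair $(R,G)$ with $G$ nonabelian. In particular, for $R=H\FF_p$ and nonabelian $G$ we prove only the bounds of Corollary~\ref{cor:bounds}.
\end{remark}

\end{document}
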